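\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\MM}{{\mathsf M}}

\begin{document}

\title{Gromov-Witten classes of surfaces of geometric genus 0}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Levine and Pandharipande speculated that the Gromov-Witten classes of every smooth projective variety are tautological in cohomology. We prove the speculation, in all genera and with all insertions, for every surface with $p_g=0$ except possibly those of general type whose minimal model has $K^2\geq 5$. The remaining cases with $p_g=0$ are reduced to finitely many rigid surfaces. No classification of surfaces of general type is required. The main geometric step is to show that the moduli space of surfaces of general type with $p_g=0$ contains no complete curves.
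\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Overview}
Modulo double point degenerations, every smooth projective variety is a rational combination of products of projective spaces \cite{LP}. The result led Levine and Pandharipande to speculate that all Gromov-Witten classes are tautological, as they are for toric targets.

The difficulty is one of direction. A cobordism relation can be solved for any of its terms, while the degeneration formula only passes from the special fiber to the general fiber. To treat a given variety, we must show that it actually degenerates, and that the pieces are simpler.

We carry this out for surfaces of geometric genus 0. The surfaces of general type among them are far from classified, see \cite{BCP}, so the degenerations cannot be written down. We prove their existence by an intersection calculation and then argue by induction on $K^2$.

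\subsection{Gromov-Witten classes}
We work over $\C$, and cohomology has rational coefficients. Let $X$ be a smooth projective variety. Curve classes $\beta$ are taken in $H_2(X,\Z)$ modulo torsion. For $2g-2+n>0$, there are canonical maps
$$\epsilon:\Mbar_{g,n}(X,\beta)\to\Mbar_{g,n},\qquad \mathrm{ev}:\Mbar_{g,n}(X,\beta)\to X^n.$$
The {\em Gromov-Witten classes} of $X$ are
$$\Omega^X_{g,n,\beta}(\gamma)=\epsilon_*\big(\mathrm{ev}^*\gamma\cap[\Mbar_{g,n}(X,\beta)]^{vir}\big)\in H^*(\Mbar_{g,n})$$
for $\gamma\in H^*(X^n)$. We call $X$ {\em tautological} if all of them lie in the tautological rings $RH^*(\Mbar_{g,n})$.

\vspace{8pt}
\noindent{\bf Speculation.} \cite{LP,ABPZ} {\em Every smooth projective variety is tautological.}
\vspace{8pt}

The case $\gamma=1$ was proposed in \cite{LP}, and the form with insertions in \cite{ABPZ}.

\subsection{Surfaces with $p_g=0$}
Our main result is the following.

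\begin{thm}\label{one}
Let $S$ be a smooth projective surface with $p_g(S)=0$. Suppose either
\begin{enumerate}
\item[(i)] $S$ is not of general type, or
\item[(ii)] $S$ is of general type, and its minimal model has $K^2\leq4$.
\end{enumerate}
Then $S$ is tautological.
\end{thm}

Part (i) includes the bielliptic surfaces and the Dolgachev surfaces with any number of multiple fibers. Part (ii) includes all numerical Godeaux and numerical Campedelli surfaces. The minimal surfaces with $p_g=0$ not covered by Theorem \ref{one} form finitely many deformation types.

\subsection{Rigid surfaces}
Let $\MM$ be the moduli space of canonical models of surfaces of general type with $p_g=0$ \cite{Gi}. Such surfaces satisfy
$$q=0,\qquad \chi(\sO)=1,\qquad 1\leq K^2\leq9,$$
so $\MM$ is of finite type. By a {\em rigid surface}, we mean a minimal surface of general type with $p_g=0$ which determines an isolated point of $\MM$. There are finitely many rigid surfaces, and all have $K^2\geq5$.

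\begin{thm}\label{two}
Let $S$ be a minimal surface of general type with $p_g=0$ which is not rigid. If every rigid surface $R$ with $K_R^2<K_S^2$ is tautological, then $S$ is tautological.
\end{thm}

The hypothesis is empty for $K_S^2\leq5$. In general, we obtain a finite reduction.

\begin{cor}\label{fin}
The Speculation holds for all surfaces with $p_g=0$ if and only if it holds for the finitely many rigid surfaces.
\end{cor}

Rigid surfaces exist: the fake projective planes are examples. We do {\em not} prove the Speculation for them, so it remains open even in dimension 2. Section \ref{low} verifies it for rigid surfaces in genus at most 8.

\subsection{Complete families}
The degenerations required for Theorem \ref{two} are supplied by the following result.

\begin{thm}\label{three}
The moduli space $\MM$ contains no complete curves.
\end{thm}

For a smooth family of minimal surfaces of general type over a complete curve, let $K$ and $c_2$ be the Chern classes of the relative cotangent bundle. The Bogomolov inequality gives $K^3\leq4K\cdot c_2$. If $p_g=0$, Riemann-Roch gives $K\cdot c_2=0$. But $K^3$ is positive whenever the fibers vary in moduli.

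Surfaces not of general type are treated in Sections \ref{deg} and \ref{ell}. Theorem \ref{three} is proven in Section \ref{comp}. The components of the resulting degenerations are studied in Section \ref{lim}, and the induction is completed in Section \ref{pf}.

\subsection{Earlier work}
The Speculation is known for toric varieties \cite{GP}, curves \cite{J}, and complete intersections in projective space \cite{ABPZ}. The case of Enriques surfaces follows from the degeneration of \cite{MP}, as noted in \cite{ABPZ}. Maulik and Ranganathan \cite{MR} prove it for a large class of toric complete intersections, and show that it passes from the strata of a normal crossings degeneration to the general fiber. The latter theorem is our essential Gromov-Witten input. In these works the degenerations are constructed explicitly.

The inequality of Lemma \ref{bog} is a form of the relative Bogomolov inequality of Moriwaki \cite{Mo}. The comparison of volumes in Section \ref{lim} is a standard technique in the study of stable surfaces.

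\section{Degenerations}\label{deg}

\subsection{Semistable families}
A {\em semistable family} is a flat morphism $\sX\to T$ from a smooth projective variety to a smooth projective curve whose fibers are connected reduced divisors with simple normal crossings. We use four known results.
\begin{enumerate}
\item[(T1)] Points, smooth projective curves, and smooth projective toric varieties are tautological \cite{GP,J}.
\item[(T2)] Products of tautological varieties are tautological \cite{Beh}.
\item[(T3)] In a smooth projective family over a connected base, all fibers are tautological if one is. This is the deformation invariance of the virtual class.
\item[(T4)] If all the closed strata of one fiber of a semistable family are tautological, then the smooth fibers are tautological \cite[Theorem C]{MR}.
\end{enumerate}
For families of surfaces, the double curves and triple points are covered by (T1). Only the irreducible components need be checked in (T4).

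Let $\mathcal V\to T$ be a morphism from a projective variety onto a smooth curve, with geometrically integral generic fiber. By semistable reduction \cite{KKMS}, there exist a finite cover $T'\to T$, a semistable family $\sX\to T'$, and a birational morphism $\sX\to\mathcal V\times_TT'$ over $T'$.

\begin{lem}\label{def}
Let $\{S_t\}$ be a smooth proper complex analytic family of projective surfaces with $p_g=0$ over a connected base. If one fiber is tautological, then all are.
\end{lem}

\begin{proof}
Choose a very ample line bundle on $S_t$ with no higher cohomology. Since $H^2(S_t,\sO)=0$, the line bundle extends to the nearby fibers, together with its sections. The nearby fibers then lie in one connected component of the locus of smooth surfaces in a Hilbert scheme. By (T3), the property of being tautological is locally constant in $t$.
\end{proof}

\subsection{Birational invariance}
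The results of this subsection are known, see the introduction of \cite{MR}. We deduce them from (T1)-(T4).

\begin{lem}\label{bun}
Let $N$ be a line bundle on a smooth projective curve $D$. Then $\P(\sO_D\oplus N)$ is tautological.
\end{lem}

\begin{proof}
Write $N=\sO_D(\sum a_ip_i)$ with distinct points $p_i$. Let $\mathcal D$ be the blow-up of $D\times\P^1$ at the points $(p_i,0)$, and let $P_i\subset\mathcal D$ be the strict transform of $p_i\times\P^1$. The family
$$\P\Big(\sO_{\mathcal D}\oplus\sO_{\mathcal D}\big(\textstyle\sum a_iP_i\big)\Big)\to\P^1$$
is semistable with general fiber $\P(\sO_D\oplus N)$. The components over $0$ are $D\times\P^1$ and Hirzebruch surfaces. The Lemma follows from (T1), (T2), and (T4).
\end{proof}

\begin{prop}\label{bir}
For smooth projective surfaces, being tautological is a birational invariant. Every uniruled surface is tautological.
\end{prop}

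\begin{proof}
We need only compare $S$ with its blow-up $\mathrm{Bl}_pS$ at a point. The deformation to the normal cone of $p\in S$ has special fiber $\mathrm{Bl}_pS\cup\P^2$. Hence $S$ is tautological if $\mathrm{Bl}_pS$ is.

Conversely, let $S$ be tautological, and let $D\subset S$ be a smooth connected curve through $p$. The deformation to the normal cone of $D$ has special fiber $S\cup P$, where
$$P=\P(\sO_D\oplus\sO_D(D)).$$
The strict transform of $p\times\P^1$ is a section meeting $P$ at a point $x$ away from the double curve. After blowing up the section, we obtain a semistable degeneration
\begin{equation}\label{blow}
\mathrm{Bl}_pS\ \rightsquigarrow\ S\cup\mathrm{Bl}_xP.
\end{equation}
Repeat the construction for $x\in P$, taking the ruling through $x$ as the curve. We find $\mathrm{Bl}_xP$ degenerates to the union of $P$ and a one point blow-up of $\P^1\times\P^1$. The first is tautological by Lemma \ref{bun}, and the second is toric. So $\mathrm{Bl}_xP$ is tautological, and then $\mathrm{Bl}_pS$ is by \eqref{blow}.

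A uniruled surface is birational to $D\times\P^1$ for a curve $D$, which proves the second claim.
\end{proof}

From now on, a singular irreducible projective surface is called tautological if its resolutions are.

\section{Elliptic surfaces}\label{ell}

\subsection{Quotients of products}
Let $G$ be a finite group acting on a smooth projective curve $F$. Let $\sB\to T$ be a semistable family of curves on which $G$ acts fiberwise. The actions need not be faithful, and $G$ acts diagonally on products.

\begin{lem}\label{quot}
Let $0\in T$. Suppose $(B'\times F)/G'$ is tautological for every component $B'$ of the fiber $B_0$, where $G'\subset G$ is the stabilizer of $B'$. Then $(B_t\times F)/G$ is tautological for all but finitely many $t\in T$.
\end{lem}

\begin{proof}
Apply semistable reduction to $(\sB\times F)/G\to T$. We replace $T$ by the resulting cover, $0$ by a preimage, and $\sB$ by the minimal resolution of its pull-back. The new components of $B_0$ are rational. The associated quotients are uniruled, so the hypothesis still holds by Proposition \ref{bir}. We now have a smooth 3-fold $\sY=\sB\times F$ and a semistable family $\sX\to T$ birational to $\sY/G$.

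A component $Y$ of $X_0$ determines a divisorial valuation of $\C(\sY)^G$. Extend it to a divisorial valuation $w$ of $\C(\sY)$. The center of $w$ on $\sY$ lies over $0$. There are two cases.

If the center is a divisor $B'\times F$, then $Y$ is birational to the image of this divisor in $\sY/G$, and hence to $(B'\times F)/G'$.

Otherwise, $w$ is exceptional over the smooth variety $\sY$. By Abhyankar's theorem \cite[VI.1.2]{Ko1}, the residue field of $w$ is ruled. It is a finite extension of $\C(Y)$, so $Y$ is uniruled.

In both cases $Y$ is tautological. We conclude by (T4) and Proposition \ref{bir}.
\end{proof}

\subsection{Modular families}
Let $N\geq3$, and let $\sE\to X(N)$ be the elliptic modular surface of level $N$. The family is semistable, and the fibers over the cusps are cycles of $N$ rational curves. The group
$$(\Z/N)^2\rtimes\{\pm1\}$$
acts fiberwise on $\sE$ by torsion translations and inversion. At each cusp, the translations rotate the cycle via a surjection $(\Z/N)^2\to\Z/N$. Up to sign, every surjection occurs at some cusp.

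\begin{lem}\label{mod}
Let $C$ be a smooth projective curve.
\begin{enumerate}
\item[(i)] If $G\subset(\Z/N)^2\rtimes\{\pm1\}$ acts on $C$, then $(E_t\times C)/G$ is tautological for general $t\in X(N)$.
\item[(ii)] Let $A$ be a finite group of translations of any elliptic curve $E$. If $A$ acts on $C$, then $(E\times C)/A$ is tautological.
\end{enumerate}
\end{lem}

\begin{proof}
The components over a cusp are rational, so (i) follows from Lemma \ref{quot}. For (ii), choose $N\geq3$ with $A\subset E[N]$. Since $A$ acts freely on the smooth fibers of $\sE$, the surfaces $(E_t\times C)/A$ form a smooth projective family over the complement of the cusps. One fiber is $(E\times C)/A$. Apply (i) and (T3).
\end{proof}

\subsection{Regular surfaces}

\begin{prop}\label{reg}
A minimal surface $S$ with $p_g=q=0$ and Kodaira dimension $0$ or $1$ is tautological.
\end{prop}

\begin{proof}
By the classification of surfaces \cite{Bea}, $S$ has a relatively minimal elliptic fibration over $\P^1$ and has Euler number 12. Let $m_1,\ldots,m_r$ be the multiplicities of the multiple fibers, and let $m$ be their least common multiple.

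We construct a second surface with the same data. Choose $N\geq3$ divisible by $m$, and let
$$G=\Z/m\rtimes\{\pm1\}\subset(\Z/N)^2\rtimes\{\pm1\}.$$
Choose $\rho_i\in\Z/m$ of order $m_i$ and an involution $s_1\in G\setminus(\Z/m)$. The equation
$$\rho_1\cdots\rho_r\,s_1s_2=1$$
defines another involution $s_2\in G\setminus(\Z/m)$. These elements generate $G$, so they are the local monodromies of a connected $G$-cover $C\to\P^1$.

Let $S'$ be the minimal resolution of $(E_t\times C)/G$ for general $t$. By Lemma \ref{mod}, $S'$ is tautological. Consider the elliptic fibration $S'\to C/G=\P^1$. Since $\rho_i$ acts on $E_t$ by translation, it produces a fiber of multiplicity $m_i$ with smooth reduction. Each $s_j$ has four fixed points on $E_t$ and produces a fiber of type $I_0^*$. All other fibers are smooth. Hence $S'$ is relatively minimal, with Euler number 12 and multiplicities $m_1,\ldots,m_r$.

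Relatively minimal elliptic surfaces with the same positive Euler number, base genus, and multiplicities are deformation equivalent \cite[Theorem I.7.6]{FM}. Every surface in such a deformation from $S$ to $S'$ has $b_1=0$ and $p_g=0$, and is therefore projective. Lemma \ref{def} completes the proof.
\end{proof}

\subsection{Irregular surfaces}

\begin{prop}\label{irr}
A minimal surface $S$ with $p_g=0$ and $q\geq1$ is tautological.
\end{prop}

\begin{proof}
We may assume $S$ is not ruled. By \cite[Theorem VI.13]{Bea},
$$S\cong(B\times F)/G,$$
where the finite group $G$ acts faithfully on the curves $B$ and $F$, the quotient $B/G$ is elliptic, and one of the following holds:
\begin{enumerate}
\item[I.] $B$ is elliptic, and $G$ acts on $B$ by translations.
\item[II.] $F$ is elliptic, and $G$ acts freely on $B\times F$.
\end{enumerate}
Case I is part (ii) of Lemma \ref{mod}. In case II, the curve $F$ with its $G$-action may be rigid, so we degenerate $B$ instead.

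Let $A\subset G$ be the subgroup acting on $F$ by translations. The quotient $G/A$ is cyclic, say of order $k$. Every element of $G\setminus A$ has a fixed point on $F$ and therefore none on $B$. Hence $G/A$ acts freely on $B/A$. The curve $B/A$ is thus elliptic, and $G/A$ is generated by a translation $\tau$ of order $k$.

By the Riemann existence theorem, the cover $B\to B/G$ deforms with its base and branch points. So $B$ is a fiber of a smooth family of $G$-curves $\sB_U\to U$ over a smooth connected curve, for which the $j$-invariant of $B_u/G$ is not constant. The action of $G$ on $\sB_U\times F$ is free. By (T3), it suffices to treat $(B_u\times F)/G$ for general $u$.

Choose $N\geq3$ divisible by $k$. After a finite base change, $\sB_U/A$ is the pull-back of $\sE$ by a nonconstant map $U\to X(N)$, and $\tau$ is an element of order $k$ in $(\Z/N)^2$. After a further base change, the minimal regular model of $\sB_U$ over the completion $T$ of $U$ is a semistable family $\sB\to T$. The action of $G$ extends to $\sB$.

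There is a surjection $(\Z/N)^2\to\Z/N$ which is injective on $\langle\tau\rangle$. Choose $0\in T$ over a corresponding cusp. No nontrivial power of $\tau$ fixes a point or preserves a component of the cycle of rational curves at this cusp.

Let $B'$ be a component of $B_0$ with stabilizer $G'$. The valuation of $\C(\sB)$ defined by $B'$ restricts to a valuation of $\C(\sB)^A$. The center of the latter on $\sE\times_{X(N)}T$ is a point or a component of the cycle, and is preserved by $G'$. Therefore
$$G'\subset A.$$
So $G'$ acts on $F$ by translations, and $(B'\times F)/G'$ is tautological by part (ii) of Lemma \ref{mod}. Lemma \ref{quot} now applies.
\end{proof}

Propositions \ref{bir}, \ref{reg}, and \ref{irr} together prove part (i) of Theorem \ref{one}.

\section{Complete families}\label{comp}

\subsection{Simultaneous resolution}
Let $T$ be a smooth connected projective curve, and let
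$$\sS\to T$$
be a flat projective family of canonical models of surfaces of general type with $p_g=0$. The fibers have Du Val singularities. After a finite base change, there is a simultaneous minimal resolution $\mu:\sY\to\sS$ \cite{Ar}. Here, $\sY$ is a smooth proper algebraic space, which we view as a compact complex manifold. The map $f:\sY\to T$ is smooth. Let
$$V=\Omega_{\sY/T},\qquad K=c_1(V)=\mu^*K_{\sS/T},\qquad c_2=c_2(V).$$

\begin{lem}\label{rr}
We have $K\cdot c_2=0$.
\end{lem}

\begin{proof}
Let $h$ be the genus of $T$. The fibers have $p_g=q=0$, so $Rf_*\sO_{\sY}=\sO_T$ and
$$\chi(\sO_{\sY})=1-h.$$
Let $\theta=f^*K_T$. The cotangent sequence gives
$$c(\Omega_{\sY})=(1+\theta)(1+K+c_2),\qquad\theta^2=0.$$
By Noether's formula, $K^2+c_2$ has degree 12 on a fiber. By Hirzebruch-Riemann-Roch,
\begin{align*}
-24\,\chi(\sO_{\sY})&=(K+\theta)\cdot(c_2+K\theta)\\
&=K\cdot c_2+\theta\cdot(K^2+c_2)\\
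&=K\cdot c_2+24(h-1).
\end{align*}
Comparing the two evaluations proves the Lemma.
\end{proof}

\subsection{The Bogomolov inequality}

\begin{lem}\label{bog}
We have $K^3\leq4K\cdot c_2$.
\end{lem}

\begin{proof}
For sufficiently divisible $m$, the direct image of $\sO_{\sS}(mK_{\sS/T})$ on $T$ is nef \cite{Fu}, and its pull-back surjects onto $\sO_{\sS}(mK_{\sS/T})$. Hence $K_{\sS/T}$ is nef. It is also relatively ample. If $\Phi$ denotes the class of a fiber, then
$$H=K_{\sS/T}+\delta\Phi$$
is ample for every rational $\delta>0$.

Fix $t\in T$. The reflexive cotangent sheaf of the canonical model $S_t$ is slope semistable with respect to $K_{S_t}$ \cite{Gu}. Let $m$ be large and divisible. A general curve $C\in|mK_{S_t}|$ is smooth and avoids the singular points of $S_t$, so we may view $C$ as a curve in $\sY$. By Flenner's restriction theorem \cite{Fl}, the bundle $V|_C$ is semistable.

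We may also assume $mH$ is very ample and
$$H^0(\sS,mH)\to H^0(S_t,mK_{S_t})$$
is surjective. Let $Z\subset\sY$ be the preimage of a general member of $|mH|$. By Bertini's theorem, $Z$ is smooth and connected. As a smooth Moishezon surface, $Z$ is projective. The fiber of $Z\to T$ over $t$ is a curve $C$ as above.

Suppose $c_1(V|_Z)^2>4c_2(V|_Z)$. By Bogomolov's instability theorem \cite{Bog}, there is a line bundle $L\subset V|_Z$ with torsion-free quotient for which
$$\xi=2c_1(L)-K|_Z$$
has positive square and positive degree against ample divisors. The fiber $C$ is nef and numerically nonzero, so $\xi\cdot C>0$ by the Hodge index theorem. The map $L\to V|_Z$ vanishes at only finitely many points. Hence $L|_C$ destabilizes $V|_C$, a contradiction.

We conclude
$$(4c_2-K^2)\cdot(K+\delta\,\mu^*\Phi)\geq0.$$
The Lemma is obtained by letting $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{three}}
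Let $\overline{\MM}$ be the closure of $\MM$ in the moduli space of stable surfaces of Koll\'ar, Shepherd-Barron, and Alexeev. The latter is the coarse space of a proper Deligne-Mumford stack for each value of $K^2$, see \cite{Ko2}. Every complete irreducible curve in $\overline{\MM}$ is therefore the image of a smooth projective curve $T$ carrying a stable family $\sS\to T$.

The CM line bundle is ample on the moduli space of stable surfaces \cite{PX}, and its degree on $T$ is a positive multiple of $K_{\sS/T}^3$. Hence
$$K_{\sS/T}^3>0,$$
and the inequality persists after finite base change. If the curve lies in $\MM$, all the fibers are canonical models. Lemmas \ref{rr} and \ref{bog} then give $K^3_{\sS/T}\leq0$, which is impossible. \qed

\section{Stable limits}\label{lim}

\subsection{Construction}\label{con}
Let $S$ be a minimal surface of general type with $p_g=0$ which is not rigid. Choose an irreducible curve in $\MM$ through the canonical model of $S$, and take its closure in $\overline{\MM}$. We obtain a stable family $\sS\to T$ over a smooth projective curve with the canonical model of $S$ as a fiber. By Theorem \ref{three}, there is a point $0\in T$ for which
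\begin{equation}\label{bad}
S_0\ \text{is not a normal surface with at worst Du Val singularities.}
\end{equation}

Stable families are preserved by base change. By semistable reduction, we may assume there is a semistable family $\sX\to T$ and a birational morphism
$$\nu:\sX\to\sS$$
over $T$. Our goal is to show the components of $X_0$ are simpler than $S$.

\begin{prop}\label{drop}
Every component $Y$ of $X_0$ has $p_g(Y)=0$. If $Y$ is of general type, then its minimal model $Y_{min}$ satisfies
$$K_{Y_{min}}^2<K_S^2.$$
\end{prop}

\subsection{Geometric genus}
The numbers $h^i(X_t,\sO)$ are constant in a semistable family, since the fibers are Du Bois \cite[Section 2.5]{Ko2}. Hence $H^2(X_0,\sO)=0$. The kernel of $\sO_{X_0}\to\sO_Y$ has support of dimension at most 2, so
$$H^2(X_0,\sO)\to H^2(Y,\sO)$$
is surjective. The first claim of Proposition \ref{drop} follows.

\subsection{Exceptional components}

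\begin{lem}\label{exc}
If $Y$ is contracted by $\nu$, then $Y$ is uniruled.
\end{lem}

\begin{proof}
For every $t$, the pair $(\sS,S_t)$ is log canonical and $S_t$ is Cartier. The general fiber has canonical singularities. Therefore $\sS$ has canonical singularities. By Hacon and McKernan \cite{HM}, the fibers of a resolution of a variety with klt singularities are rationally chain connected.

Let $y\in Y$ be a general point. The fiber of $\nu$ through $y$ is positive dimensional, so it contains an irreducible rational curve through $y$. The curve lies in $X_0$, and $Y$ is the only component of $X_0$ containing $y$. Hence the curve lies in $Y$.
\end{proof}

\subsection{Volumes}
We now prove the second claim of Proposition \ref{drop}. Let $Y$ be of general type. By Lemma \ref{exc}, $Y$ is birational to a component $W$ of the normalization of $S_0$. Let $D\subset W$ be the conductor. The divisor $K_W+D$ is ample, and $K_S^2=K_{S_0}^2$ is the sum of the squares of these divisors over all the components. In particular,
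\begin{equation}\label{vol}
(K_W+D)^2\leq K_S^2.
\end{equation}

Let $\rho:\widetilde W\to W$ be the minimal resolution, and write
$$P=\rho^*(K_W+D)=K_{\widetilde W}+\Delta.$$
Since the resolution is minimal, the $\Q$-divisor $\Delta$ is effective.

We claim $\Delta\neq0$. Otherwise $D=0$, and $W$ has at worst Du Val singularities. A stable surface is connected and $S_2$, hence connected in codimension 1. So $D=0$ forces $S_0$ to be irreducible and normal. Then $S_0=W$, contradicting \eqref{bad}.

Let $Q$ be the pull-back of $K_{Y_{min}}$ to $\widetilde W$. Both $P$ and $Q$ are nef, and $Q^2>0$. The difference
$$\Gamma=P-Q=(K_{\widetilde W}-Q)+\Delta$$
is effective and nonzero. We have
$$P^2-Q^2=\Gamma\cdot P+\Gamma\cdot Q\geq0.$$
If equality holds, then $\Gamma\cdot P=\Gamma\cdot Q=0$, and so $\Gamma^2=0$. By the Hodge index theorem, $\Gamma$ is then numerically trivial, which is impossible for a nonzero effective divisor. Together with \eqref{vol}, we find
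$$K^2_{Y_{min}}=Q^2<P^2\leq K_S^2.$$
The proof of Proposition \ref{drop} is complete. \qed

\section{Theorems \ref{one} and \ref{two}}\label{pf}

\subsection{Proof of Theorem \ref{two}}
We use induction on $K_S^2$. Let $\sS\to T$ and $\sX\to T$ be the families of Section \ref{con}, and let $Y$ be a component of $X_0$. By Proposition \ref{drop}, $p_g(Y)=0$.

If $Y$ is not of general type, then $Y$ is tautological by part (i) of Theorem \ref{one}. If $Y$ is of general type, then $K^2_{Y_{min}}<K_S^2$. The surface $Y_{min}$ is tautological by hypothesis if it is rigid, and by induction if it is not. Hence $Y$ is tautological by Proposition \ref{bir}.

By (T4), the general fiber $X_t$ is tautological. By Proposition \ref{bir}, so is the minimal resolution of the general fiber $S_t$. The points of $T$ over which the fiber of $\sS$ is a canonical model form a connected open set. By simultaneous resolution, the minimal resolutions of these fibers are deformation equivalent. One of them is $S$, so $S$ is tautological by Lemma \ref{def}. \qed

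\subsection{Proofs of Theorem \ref{one} and Corollary \ref{fin}}
Part (i) of Theorem \ref{one} was proven in Section \ref{ell}. For part (ii), we may assume $S$ is minimal by Proposition \ref{bir}. Since $H^0(S,T_S)=0$, the Kuranishi space of $S$ has dimension at least
$$h^1(T_S)-h^2(T_S)=10\chi(\sO_S)-2K_S^2=10-2K_S^2.$$
The map to the Kuranishi space of the canonical model is finite \cite{BW}, and the canonical model has finitely many automorphisms. Hence
$$\dim_{[S]}\MM\geq10-2K_S^2.$$
In particular, no surface with $K^2\leq4$ is rigid. Theorem \ref{two} then applies to $S$ with an empty hypothesis.

Corollary \ref{fin} follows from part (i) of Theorem \ref{one}, Theorem \ref{two}, and Proposition \ref{bir}. \qed

\subsection{The remaining surfaces}\label{low}
For the surfaces not covered above, known results on $\Mbar_{g,n}$ give the Speculation in a range of genera.

\begin{prop}
Let $S$ be a minimal surface of general type with $p_g=0$. If
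$$g\leq8+K_S\cdot\beta,$$
then every class $\Omega^S_{g,n,\beta}(\gamma)$ is tautological. In particular, all the Gromov-Witten classes of $S$ of genus at most $8$ are tautological.
\end{prop}

\begin{proof}
Since $S$ has no odd cohomology, all its Gromov-Witten classes have even degree. In genus 0 and 1, the even cohomology of $\Mbar_{g,n}$ is tautological \cite{Ke,Pe}.

Let $g\geq2$, and let $\gamma=\gamma_1\otimes\cdots\otimes\gamma_n$ with homogeneous factors. An insertion of the identity corresponds to pull-back by a forgetful map, which preserves tautological classes. We may therefore assume $\deg\gamma_i\geq2$ for all $i$. The class $\Omega^S_{g,n,\beta}(\gamma)$ then has complex dimension
$$g-1-K_S\cdot\beta+n-\tfrac12\sum_i\deg\gamma_i\ \leq\ g-1-K_S\cdot\beta\ \leq\ 7.$$
The homology group $H_k(\Mbar_{g,n})$ is tautological for all even $k\leq14$ \cite{CLP}, which proves the first claim. The second follows because $K_S$ is nef.
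\end{proof}

\end{document}
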